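\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{Tight Update-Time Lower Bounds for Linear Sketches\\ and History-Independent Streaming Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A turnstile streaming algorithm is history independent if its memory is a function of its coins and the current vector $x\in\Z^n$. Every linear sketch has this property. We show that such an algorithm with $S$ cells of $\Theta(\log n)$ bits must change $\Omega(\lambda/\log(2+S/\lambda))$ cells per update. Here $\lambda=\log n$ for heavy hitters, even at constant failure probability, and $\lambda=\log(1/\delta)$ for point queries and norm estimation with failure probability $\delta\ge n^{-O(1)}$. The bound allows adaptive updates and arbitrary decoders, and Count-Sketch attains it at constant accuracy. For non-adaptive updates we also obtain the tight dependence on the accuracy, and hence the optimal column sparsity of linear sketches. The previous bound for randomized sketches, due to Larsen, Nelson and Nguyen (STOC 2015), was $\Omega(\sqrt{\log n/\log\log n})$. It required non-adaptive updates and polynomially small failure probability.
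\end{abstract}

\section{Introduction}

Linear sketching is the standard way to summarize a stream with insertions and deletions. It underlies the classical algorithms for norm estimation~\cite{AMS99,TZ12}, frequency estimation and heavy hitters~\cite{CCF04,CM05}. The space that these tasks need is well understood~\cite{JST11,JW13}. Much less is known about the time needed for an update, which is often the bottleneck when the stream is fast.

We work in the following model. A vector $x\in\Z^n$, initially zero, receives at most $n^3$ updates $x_i\gets x_i+\Delta$ with $|\Delta|\le n$. The algorithm has $S$ memory cells of $w=\Theta(\log n)$ bits. It tosses its coins before the stream begins and may read them for free. The memory after an update is an arbitrary function of the coins, the update and the previous memory.

\begin{definition}\label{def:model}
An algorithm is \emph{history independent} if, for each outcome of the coins, there is a map $\varphi$ such that the memory after any stream with final vector $x$ is $\varphi(x)$. Let $t\ge1$. The algorithm has \emph{update time} $t$ if each update of any fixed stream changes at most $t$ cells in expectation. It has \emph{non-adaptive update time} $t$ if there are sets of cells $T_1,\dots,T_n$, depending only on the coins, such that $\E|T_i|\le t$ and updates to $x_i$ change only cells of $T_i$.
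\end{definition}

Reading is free in this definition, so a lower bound on $t$ is also a lower bound in the cell-probe and word RAM models. The property is the canonical-representation form of strong history independence~\cite{NT01,HHMPR05}, and in the streaming literature it is called path independence~\cite{Gan08,LNW14}. An algorithm that stores $\Pi x$, for a matrix $\Pi$ over the integers or over a finite abelian group, is history independent under any fixed encoding of $\Pi x$. If each counter has its own cell, then the column sparsity of $\Pi$ is a non-adaptive update time.

For $p\in[1,2]$ we consider three problems. In each of them a query may fail with probability $\delta$.
\begin{itemize}[itemsep=0pt]
\item \emph{Heavy hitters}: output a set containing every $i$ with $|x_i|\ge\eps\|x\|_p$ and no $i$ with $|x_i|<\eps\|x\|_p/2$.
\item \emph{Point query}: given $i$, estimate $x_i$ within $\eps\|x\|_p$.
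\item \emph{Norm estimation}: estimate $\|x\|_p$ within $\eps\|x\|_p$.
\end{itemize}
Throughout, $n^{-1/4}\le\eps\le\eps_0\triangleq10^{-3}$ and $n^{-O(1)}\le\delta\le1/3$. We put
\[
\lambda\triangleq\begin{cases}\log n&\text{for heavy hitters,}\\ \log(1/\delta)&\text{for point query and norm estimation.}\end{cases}
\]

Count-Sketch~\cite{CCF04,TZ12} and Count-Min~\cite{CM05} keep $\Theta(\lambda)$ independent hash tables and modify each of them on every update. Thus they have $t=\Theta(\lambda)$, and later sketches with faster queries~\cite{LNNT16} have the same update time. This raises the following question.

\begin{center}\it
Must a sketch for these problems spend logarithmic time on an update?
\end{center}

Larsen, Nelson and Nguyen~\cite{LNN15} asked this for streaming algorithms in two forms: whether the factor $\log(1/\delta)$ in the update time is needed, and whether heavy hitters need about $\log n$ time. For randomized non-adaptive algorithms, history independent or not, they proved $t=\Omega(\log(1/\delta)/\sqrt{\log n\log(eS/t)})$ for point query and norm estimation, and a related bound for heavy hitters. With polylogarithmic space and $\delta=n^{-\Theta(1)}$ these bounds are $\Omega(\sqrt{\log n/\log\log n})$, and for constant $\delta$ they are trivial. To our knowledge nothing stronger was known even for linear sketches with arbitrary decoders. Logarithmic bounds were known for deterministic non-adaptive algorithms~\cite{LNN15}, and for matrices whose estimate of $\|x\|_2$ is required to be $\|\Pi x\|_2$~\cite{NN13}. We know of no superconstant bound for these problems that allows adaptive updates.

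Some restriction on the algorithm is necessary. For $p=2$, constant $\eps$ and $\delta=n^{-\Theta(1)}$, Alman and Yu~\cite{AY20} achieve update time $O(\log^{0.582}n)$ with $O(\log n)$ words by buffering updates. Their algorithm is adaptive, and its memory depends on the history. They also show that a bound $\log^{\Omega(1)}n$ for unrestricted algorithms would imply that the matrix multiplication exponent exceeds $2$.

\paragraph{Our contributions.} We answer both forms of the question affirmatively for all history-independent algorithms.
\begin{enumerate}[label=(\roman*)]
\item With non-adaptive updates, and in particular for the column sparsity of linear sketches, we prove $t=\Omega(\lambda/\log(2+\eps^pS/\lambda))$ (Theorem~\ref{thm:nonadaptive}). This is $\Omega(\lambda)$ at space $O(\eps^{-p}\lambda)$. Count-Sketch matches the whole trade-off for point query, and for all three problems when $p=2$ (Remark~\ref{rem:tight}). The proof also applies to real matrices. It shows that randomized $\ell_p/\ell_p$ sparse recovery from $O(k\log(n/k))$ measurements needs $\Omega(\log(n/k))$ nonzeros in some column (Theorem~\ref{thm:real}), which is attained for $p=2$ in~\cite{NS19}.
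\item With arbitrary adaptive updates, we prove $t=\Omega(\lambda/\log(2+S/\lambda))$ (Theorem~\ref{thm:adaptive}). This is tight in the same cases when $\eps$ is constant; we do not claim tightness as $\eps\to0$. Hence $\ell_2$ heavy hitters in $\Theta(\log n)$ words take $\Theta(\log n)$ time with history independence, against $O(\log^{0.582}n)$ without it~\cite{AY20}. So history independence has an unconditional cost in the cell-probe model. Buchbinder and Petrank~\cite{BP06} proved separations of this kind for comparison-based heaps and queues.
\end{enumerate}

\subsection{Our Techniques}

Our plan resembles the lower bounds of Li and Liu~\cite{LL22} for sparse subspace embeddings, and draws on their use of many scales. They show that the effect of colliding columns survives whatever the other columns contribute, and they replicate a block of the input to create many collisions. Since the scale at which a column keeps its mass is unknown, they use a hard instance for every geometric scale and add up the resulting constraints against the squared norm of a column.

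Their measure of a collision is an inner product, which says nothing about an arbitrary decoder. We measure collisions by information instead, and the $tw$ bits that an update can modify take the place of the squared norm. We also use the idea of grouping updates by the cells they touch from~\cite{LNN15}, and geometrically weighted inputs as in the space lower bounds of~\cite{DIPW10,JST11}.

\subsubsection{Tight lower bound for non-adaptive updates}

Suppose that $\eps$ is constant and $\lambda=\log n$. Two indices collide if they have the same set $T_i$. The proof in~\cite{LNN15} runs the algorithm on about $t$ colliding indices. Such an input has probability about $(t/S)^{t^2}$, and the algorithm may fail on it once this is below $\delta$. This is the source of the square root. We never ask the algorithm to be correct on a colliding input.

We build noise in $L$ layers of geometrically increasing weight. Each layer consists of $K\approx S/t$ independent copies of a spike at a random position, and $L\approx\log n/\log(2K)$. Consider one more spike of the $\ell$-th weight. Under the first $\ell-1$ layers it can be located, so the memory holds $\Omega(\log n)$ bits about it. Once layer $\ell$ is added, it is one of $K+1$ identically distributed spikes, and the memory holds little about it. So layer $\ell$ erases $\Omega(\log n)$ bits about this spike.

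Now take $L$ colliding spikes, one of each weight. Their sum affects only $t$ cells, so there are only $tw$ bits to erase. Conditioning on the common set of cells costs $O(t\log(2K))$ bits per spike. A concavity property shows that the other spikes cannot reduce the amount erased by a layer. Summing over the layers gives $L\cdot(\Omega(\log n)-O(t\log(2K)))\le O(tw)$, which is the desired bound.

\subsubsection{Lower bound for adaptive updates}

\paragraph{Generalizing collisions.} An adaptive algorithm has no sets $T_i$, and it may react to a collision by writing elsewhere. We therefore start from a uniformly random vector $U$, resample one coordinate, and freeze all the cells that did not change. Given the frozen cells, the memory has at most $tw$ bits of entropy. We show that at most scales $U$ still has many neighbours with the same frozen cells. These neighbours replace the colliding spikes.

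\paragraph{Controlling the amplitudes.} We can prescribe the order of magnitude of the step from $U$ to such a neighbour, but its exact value depends on the coins. The algorithm could be wrong on precisely these values. History independence lets us add memory states and multiply them by integers. Division with remainder then converts a spike of uncontrolled amplitude into one of fixed amplitude, at a small cost in information.

\section{Preliminaries}

Logarithms are binary, $[n]=\{1,\dots,n\}$, and $n$ is sufficiently large. We write $H$ for entropy and $I$ for mutual information. Implied constants depend only on those in $w=\Theta(\log n)$ and $\delta\ge n^{-O(1)}$. All streaming algorithms below are history independent.

Every integer vector that we use, including every partial sum, has $\ell_1$-norm $O(n^2)$. It can thus be inserted or deleted within the allowed stream length. Appending the same updates to two streams shows that, for fixed coins,
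\begin{equation}\label{eq:cong}
\varphi(x)=\varphi(x')\quad\Longleftrightarrow\quad\varphi(x+y)=\varphi(x'+y).
\end{equation}
By replacing one summand at a time, we see that $\varphi(x)$ and $\varphi(y)$ determine $\varphi(x+y)$. Taking $y=-x-x'$ in~\eqref{eq:cong} shows that $\varphi(x)$ determines $\varphi(-x)$. Hence $\varphi(x)$ determines $\varphi(jx)$ for each fixed integer $j$.

We use the three problems only through the following task. Let $\eta\triangleq10^{-4}$.

\begin{definition}[Locator]
Let $kq\le n$, and identify the first $kq$ coordinates with $[k]\times[q]$, viewed as $k$ blocks of size $q$. For $a\in[q]^k$ let $v(a)\triangleq\sum_{j\in[k]}e_{(j,a_j)}$. A vector $z$ is \emph{$A$-light} if $\|z\|_\infty\le\eta A$ and $\|z\|_p\le\eta k^{1/p}A$. An algorithm is a \emph{$(k,q)$-locator} if for each $A\in[n]$ there is a decoder with the following property. For all $a\in[q]^k$, all $A$-light $z\in\Z^n$ and all $j\in[k]$, it finds $a_j$ from the coins and $\varphi(Av(a)+z)$ with probability at least $2/3$.
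\end{definition}

\begin{lemma}\label{lem:locator}
Let $k=\lfloor(\eps_0/\eps)^p\rfloor$. An algorithm for any of the three problems is both a $(k,q)$-locator and a $(1,q)$-locator, for some $q$ with $\lambda=O(1+\log q)$.
\end{lemma}
\begin{proof}
Take $q=\lfloor\sqrt n\rfloor$ for heavy hitters and $q=\lfloor\min\{\sqrt n,1/(3\delta)\}\rfloor$ otherwise. Since $k\le\sqrt n$, we have $kq\le n$. Let $\kappa=k^{1/p}$, so that $\eps_0/2\le\eps\kappa\le\eps_0$. Let $x=Av(a)+z$, and call the coordinates $(j,a_j)$ planted. The planted entries of $x$ are within $\eta A$ of $A$, the other entries are within $\eta A$ of $0$, and $\|x\|_p$ is within $\eta\kappa A$ of $\kappa A$.

We have $(1-\eta)A\ge\eps\|x\|_p$ and $\eta A<\eps\|x\|_p/2$. So a correct list of heavy hitters is exactly the planted set.

For point query, the decoder queries the $q$ coordinates of block $j$ and takes the largest answer. With probability at least $1-q\delta\ge2/3$ all errors are at most $2\eps_0A$, and then it is correct.

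For norm estimation, let $D=3\lceil\kappa\rceil A$. For each $u$ in block $j$, the decoder continues the stream on a copy of the memory to estimate
\[
F(u)\triangleq\|x-De_u\|_p^p=\|x\|_p^p+(D-x_u)^p-|x_u|^p .
\]
If $u$ is planted and $u'$ is not, then
\[
F(u')-F(u)\ge(D-\eta A)^p-(D-(1-\eta)A)^p\ge(1-2\eta)(\kappa A)^p/\kappa .
\]
As $\|x-De_u\|_p\le8\kappa A$, a correct answer gives $F(u)$ within $3\eps\cdot64(\kappa A)^p\le0.2(\kappa A)^p/\kappa$. So the smallest estimate is at the planted coordinate with probability at least $1-q\delta$.

Finally, a $(k,q)$-locator is a $(1,q)$-locator, since the decoder can itself add $A$ to one coordinate in each of the blocks $2,\dots,k$.
\end{proof}

In the rest of this section the coins are fixed. For finitely supported random vectors $X,Z$ and a random variable $W$, define
\[
h(Z)\triangleq H(\varphi(Z)),\qquad J(X;Z)\triangleq I(X;\varphi(X+Z)),\qquad J(X;Z\mid W)\triangleq I(X;\varphi(X+Z)\mid W).
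\]
In this notation the \emph{noise} $Z$ is always drawn independently of $(X,W)$. Thus $J(X;Z)$ is the information about $X$ that remains in the memory under the noise $Z$.

The next lemma collects the rules for $J$. Part (b) is the submodularity inequality for entropies of sums~\cite{KV83,Mad08}, and part (d) is familiar from degraded channels~\cite{Wyn75}.

\begin{lemma}\label{lem:rules}
Suppose that $Z$, $Z'$ and the triple $(X,X',W)$ are independent. No independence is assumed within the triple. Then
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $J(X;Z)=h(X+Z)-h(Z)$, and $J(X+y;Z)=J(X;Z)$ for fixed $y$;
\item $J(X;Z+Z')\le J(X;Z)$;
\item $J(X;Z\mid W)\le J(X;Z)\le J(X;Z\mid W)+I(X;W)$;
\item $J(X;Z\mid W)-J(X;Z+Z'\mid W)\le J(X;Z)-J(X;Z+Z')$;
\item $J(X+X';Z+Z')\le J(X;Z)+J(X';Z')$;
\item $J(jX;jZ)\le J(X;Z)$ for each fixed integer $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
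By~\eqref{eq:cong}, a fixed translation only relabels memory states, which gives (a). The state $\varphi(X+Z+Z')$ is a function of $\varphi(X+Z)$ and the independent vector $Z'$. Hence
\begin{equation}\label{eq:dp}
I(W;\varphi(X+Z+Z'))\le I(W;\varphi(X+Z)),
\end{equation}
and $W=X$ gives (b). Since $W\to X\to\varphi(X+Z)$ is a Markov chain,
\begin{equation}\label{eq:chain}
J(X;Z)-J(X;Z\mid W)=I(W;\varphi(X+Z))\in[0,I(X;W)].
\end{equation}
This is (c). Part (d) follows from~\eqref{eq:dp} and from~\eqref{eq:chain} applied to both $Z$ and $Z+Z'$.

For (e), the pair $(\varphi(X+Z),\varphi(X'+Z'))$ determines $\varphi(X+X'+Z+Z')$. This pair has entropy at most $h(X+Z)+h(X'+Z')$, and its entropy given $(X,X')$ is $h(Z)+h(Z')$. Now use (a) and data processing. Part (f) holds because $\varphi(X+Z)$ determines $\varphi(jX+jZ)$.
\end{proof}

We next show that a signal is hidden by independent copies of itself.

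\begin{lemma}\label{lem:replicate}
Let $Z'=Z+Y_1+\dots+Y_K$, where the summands are independent and each $Y_j$ is distributed as $Y$. Then $J(Y;Z')\le(h(Z')-h(Z))/K$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:rules}(a), $h(Z')-h(Z)=\sum_jJ(Y_j;Z+Y_1+\dots+Y_{j-1})$. By (b), each term is at least $J(Y;Z')$.
\end{proof}

Call $Z_0,\dots,Z_L$ a \emph{noise chain} if each $Z_\ell$ is the sum of $Z_{\ell-1}$ and an independent vector. The following lemma adds up the information erased at the different scales. Both main theorems rest on it.

\begin{lemma}\label{lem:budget}
For any noise chain and any jointly distributed $U,C,X_1,\dots,X_L$,
\[
\sum_{\ell=1}^L\bigl(J(X_\ell;Z_{\ell-1})-J(X_\ell;Z_\ell)\bigr)\le J(U;Z_0\mid C)+\sum_{\ell=1}^LI(X_\ell;\,C,\,U-X_\ell).
\]
\end{lemma}
\begin{proof}
Let $W_\ell=(C,U-X_\ell)$. Given $W_\ell$, the vector $U$ is a fixed translate of $X_\ell$. We apply Lemma~\ref{lem:rules}(d) conditionally on $C$, then (a), and then both halves of (c):
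\begin{align*}
J(U;Z_{\ell-1}\mid C)-J(U;Z_\ell\mid C)&\ge J(U;Z_{\ell-1}\mid W_\ell)-J(U;Z_\ell\mid W_\ell)\\
&=J(X_\ell;Z_{\ell-1}\mid W_\ell)-J(X_\ell;Z_\ell\mid W_\ell)\\
&\ge J(X_\ell;Z_{\ell-1})-I(X_\ell;W_\ell)-J(X_\ell;Z_\ell).
\end{align*}
Summed over $\ell$, the left-hand side telescopes to at most $J(U;Z_0\mid C)$.
\end{proof}

Two elementary estimates will also be needed.

\begin{fact}\label{fact}
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item For a random set $T\subseteq[S]$ and any $K\ge1$, $H(T)\le\E|T|\log K+2S/K$.
\item If $\lambda=O(t\log(2\lceil S'/t\rceil))$, then $t=\Omega(\lambda/\log(2+S'/\lambda))$.
\end{enumerate}
\end{fact}
\begin{proof}
For (i), bound the entropy by the cross-entropy with the distribution $K^{-|T|}(1+1/K)^{-S}$. For (ii), put $y=\lambda/t$ and $\sigma=S'/\lambda$. We may assume $y\ge1$. Then $2\lceil\sigma y\rceil\le2y(2+\sigma)$, so $y=O(\log(2y)+\log(2+\sigma))$. This forces $y=O(\log(2+\sigma))$.
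\end{proof}

\section{Lower Bound with the Non-Adaptivity Assumption}\label{sec:nonadaptive}

Consider an algorithm with non-adaptive update time $t$, and let $kq\le n$. Set
\[
K\triangleq\lceil S/(kt)\rceil,\qquad B\triangleq4K/\eta,\qquad L\triangleq\lfloor\log n/\log B\rfloor,\qquad A_\ell\triangleq B^\ell .
\]
Our aim is to show that $\log q=O(t\log B)$. This is trivial if $L=0$, so we assume $L\ge1$. Then $L\ge\log n/(2\log B)$.

Let $Z_0=0$. Obtain $Z_\ell$ from $Z_{\ell-1}$ by adding $K$ independent copies of $A_\ell v(a)$, with $a$ uniform in $[q]^k$. The hard instance at scale $\ell$ is $A_\ell v(a)+Z_{\ell-1}$, with a fresh uniform $a$. The weights in $Z_{\ell-1}-Z_0$ sum to at most $2KB^{\ell-1}=\eta A_\ell/2$, so this vector is always $(A_\ell/2)$-light.

We now fix the coins and define the colliding input. Let $T(a)\triangleq\bigcup_jT_{(j,a_j)}$, and let $T$ be distributed as $T(a)$ for uniform $a$. Given $T$, draw $a^1,\dots,a^L$ independently and uniformly from $\{a:T(a)=T\}$. Put $X_\ell\triangleq A_\ell v(a^\ell)$ and $U\triangleq\sum_\ell X_\ell$. Each $a^\ell$ on its own is uniform in $[q]^k$.

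\begin{lemma}\label{lem:nonadaptive}
Suppose that, for the fixed coins, some decoder errs on an expected fraction $f_\ell$ of the blocks of the hard instance at scale $\ell$. Then
\[
k\sum_{\ell=1}^L\bigl((1-f_\ell)\log q-1\bigr)\le J(U;Z_0\mid T)+L\cdot H(T)+\frac{h(Z_L)-h(Z_0)}K .
\]
\end{lemma}
\begin{proof}
Fano's inequality, applied to each block, gives $J(X_\ell;Z_{\ell-1})\ge k((1-f_\ell)\log q-1)$. Lemma~\ref{lem:replicate} gives $J(X_\ell;Z_\ell)\le(h(Z_\ell)-h(Z_{\ell-1}))/K$. Since $X_\ell$ and $U-X_\ell$ are independent given $T$, we have $I(X_\ell;T,U-X_\ell)\le H(T)$. Apply Lemma~\ref{lem:budget} with $C=T$.
\end{proof}

\begin{theorem}\label{thm:nonadaptive}
Let $p\in[1,2]$, $n^{-1/4}\le\eps\le\eps_0$ and $n^{-O(1)}\le\delta\le1/3$. If a history-independent algorithm for heavy hitters, point query or norm estimation has $S$ cells and non-adaptive update time $t$, then
\[
t=\Omega\left(\frac{\lambda}{\log(2+\eps^pS/\lambda)}\right).
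\]
\end{theorem}
\begin{proof}
Take $k$ and $q$ from Lemma~\ref{lem:locator}. The vector $U$ is reached from $0$ by updates that write only in $T$, so $\varphi(U)$ agrees with $\varphi(0)$ outside $T$. Hence $J(U;0\mid T)=H(\varphi(U)\mid T)\le w\E|T|$. Also $h(Z_L)/K\le Sw/K\le ktw$.

Now average Lemma~\ref{lem:nonadaptive} over the coins. The hard instances do not depend on the coins, so each $f_\ell$ has mean at most $1/3$. The mean of $|T|$ is at most $kt$. By Fact~\ref{fact}(i), the mean of $H(T)$ is at most $kt\log(4K)$. Dividing by $kL$, we get
\[
\tfrac23\log q-1\le\frac{2tw}L+t\log(4K)=O(t\log B).
\]
Thus $\lambda=O(t\log(2K))$. Apply Fact~\ref{fact}(ii) with $S'=S/k=\Theta(\eps^pS)$.
\end{proof}

\begin{remark}\label{rem:tight}\normalfont
The standard analysis of Count-Sketch~\cite{CCF04,TZ12} gives a matching upper bound. One table with $b$ buckets answers a point query with an error whose $p$-th absolute moment is at most $\|x\|_p^p/b$. It estimates $\|x\|_2^2$ without bias and with variance at most $2\|x\|_2^4/b$. For either task the median of $r$ tables fails with probability at most $(8/(\eps^pb))^{r/2}$. So if $\sigma=\eps^pS/\lambda$ exceeds a large constant, then $r=O(1+\lambda/\log\sigma)$ tables with $b=\Theta(S/r)$ buckets suffice, and $t=O(r)$. For $\ell_2$ heavy hitters, estimate all coordinates and the norm with accuracy $\eps/10$ and failure probability $\delta/(n+1)$.
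\end{remark}

For real matrices there is no word size. A small amount of Gaussian noise supplies one, through the channel capacity bound that Price and Woodruff~\cite{PW11} used to bound the number of rows.

\begin{theorem}\label{thm:real}
Let $p\in[1,2]$ and $1\le k\le n/2$. Let $\Pi\in\R^{m\times n}$ be a random matrix with at most $s$ nonzeros per column. Suppose that for each $x\in\R^n$, with probability at least $2/3$, a decoder given $\Pi$ and $\Pi x$ returns $\hat x$ with $\|\hat x-x\|_p\le2\min_{\|y\|_0\le k}\|x-y\|_p$. Then
\[
s=\Omega\left(\frac{\log(n/k)}{\log\bigl(2+m/(k\log(n/k))\bigr)}\right).
\]
\end{theorem}
\begin{proof}
Use the construction above with $\varphi(x)=\Pi x$, $S=m$, $t=s$, $q=\lfloor n/k\rfloor$ and $T_i$ the support of column $i$. This time start the chain at $Z_0\sim N(0,n^{-4}I_n)$, and let $h$ be differential entropy on the range of $\Pi$. For noise containing the independent summand $Z_0$, the proofs of Lemma~\ref{lem:rules}(a)--(d) are unchanged. Lemmas~\ref{lem:replicate}, \ref{lem:budget} and~\ref{lem:nonadaptive} use only these rules, so they remain valid.

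Suppose that $\|V\|_2\le n^2$ and that $\Pi V$ lies in a fixed subspace of dimension $d$. Let $P$ be the orthogonal projection onto the row space of $\Pi$. Then $PV$ lies in a fixed subspace of dimension at most $d$, and $\Pi(V+Z_0)=\Pi(PV+Z_0)$. The capacity bound for the Gaussian channel gives $J(V;Z_0)\le\frac d2\log(1+n^8)\le5d\log n$. Apply this to $U$ given $T$, and to $Z_L-Z_0$. With $w=5\log n$ we obtain $J(U;Z_0\mid T)\le ksw$ and $h(Z_L)-h(Z_0)\le mw$.

By Markov's inequality, $\|Z_0\|_1\le\eta/2$ with probability $1-O(1/n)$, and then $Z_{\ell-1}$ is $A_\ell$-light. If recovery also succeeds, then $\|\hat x-A_\ell v(a)\|_p\le3\eta k^{1/p}A_\ell$. Decode each block by the largest entry of $\hat x$ in it. A wrongly decoded block contains an error of at least $A_\ell/2$, so there are at most $6\eta k$ such blocks. Hence $f_\ell$ has mean at most $1/2$. As before, Lemma~\ref{lem:nonadaptive} gives $\log q=O(s\log B)$, and Fact~\ref{fact}(ii) finishes the proof.
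\end{proof}

\section{Removing the Non-Adaptivity Assumption}

We now let the cells changed by an update depend on the increment and on the entire memory.

\begin{theorem}\label{thm:adaptive}
Let $p\in[1,2]$, $n^{-1/4}\le\eps\le\eps_0$ and $n^{-O(1)}\le\delta\le1/3$. If a history-independent algorithm for heavy hitters, point query or norm estimation has $S$ cells and update time $t$, then
\[
t=\Omega\left(\frac{\lambda}{\log(2+S/\lambda)}\right).
\]
\end{theorem}

\begin{remark}\normalfont
The theorem also holds for expected amortized time. The proof only charges for updates to vectors with entries in $[0,n)$. Such a vector can be built with $n$ updates. We can then alternate a given update and its inverse for $n$ more steps, and by history independence all these steps change the same cells. So amortized time $t$ implies that this update changes at most $2t$ cells in expectation. Unlike the proof of Theorem~\ref{thm:nonadaptive}, the proof below does use increments of polynomial size.
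\end{remark}

By Lemma~\ref{lem:locator} the algorithm is a $(1,q)$-locator. In this section we set
\[
K\triangleq\lceil S/t\rceil,\qquad B\triangleq6K/\eta,\qquad L\triangleq\left\lfloor\frac{\log n}{5\log B}\right\rfloor,\qquad A_\ell\triangleq B^{5(\ell-1)},\qquad M\triangleq B^{5L}\le n .
\]
Again we aim at $\log q=O(t\log B)$, and again we may assume $L\ge1$. Then $L\ge\log n/(10\log B)$. The coins are fixed until Section~\ref{sec:together}.

\subsection{Finding colliding updates}

Let $U$ be uniform in $\{0,\dots,M-1\}^n$ and let $i$ be independent and uniform in $[q]$. Obtain $U'$ from $U$ by replacing $U_i$ with an independent uniform value. Let $T$ be the set of cells in which $\varphi(U)$ and $\varphi(U')$ differ. Let $C$ consist of $T$ and the common contents of the cells outside $T$. Only the cells of $T$ are unknown given $C$, so
\begin{equation}\label{eq:frozen}
J(U;0\mid C)=H(\varphi(U)\mid C)\le w\E|T| .
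\end{equation}

\begin{lemma}\label{lem:collide}
There are integer random variables $\xi_1,\dots,\xi_L$, jointly distributed with $(U,i,C)$, such that $|\xi_\ell|<BA_\ell$ always and the following holds. With $X_\ell\triangleq\xi_\ell e_i$ and $\pi_\ell\triangleq\Pr[|\xi_\ell|<A_\ell]$,
\[
I(X_\ell;\,C,\,U-X_\ell)\le2H(T)+1\quad\text{for all }\ell,\qquad\qquad\sum_{\ell=1}^L\pi_\ell\le\frac L5+\frac{H(T)}{\log B}.
\]
\end{lemma}
\begin{proof}
Write $U_{-i}$ for the coordinates of $U$ other than $i$. The variable $C$ is a function of $(T,U)$, and $U$ is independent of $i$. Hence
\begin{equation}\label{eq:index}
I(i;\,C,U)\le H(T).
\end{equation}
The variable $C$ is also a function of $(T,U')$, and $U'$ is independent of $U_i$ given $(i,U_{-i})$. Hence $I(U_i;C\mid i,U_{-i})\le H(T)$, that is,
\begin{equation}\label{eq:value}
H(U_i\mid i,U_{-i},C)\ge\log M-H(T).
\end{equation}

Write $U_i$ with $5L$ digits in base $B$. Define the \emph{deficit} of a digit as $\log B$ minus its entropy given $(i,U_{-i},C)$ and all higher digits. The deficits are nonnegative. By the chain rule and~\eqref{eq:value}, their sum is at most $H(T)$.

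Fix $\ell$ and let $P_\ell\triangleq(i,\,U_{-i},\,C,\,\lfloor U_i/(BA_\ell)\rfloor)$. Let $V$ be a conditionally independent copy of $U$ given $P_\ell$, and put $\xi_\ell\triangleq U_i-V_i$. Then $|\xi_\ell|<BA_\ell$ and $U-X_\ell=V$.

The triple $(i,C,V)$ has the same law as $(i,C,U)$, so $I(i;C,V)\le H(T)$ by~\eqref{eq:index}. This triple also determines $P_\ell$, so conditional independence gives
\[
H(\xi_\ell\mid i,C,V)=H(U_i\mid P_\ell,V)=H(U_i\mid P_\ell)\ge\log(BA_\ell)-H(T).
\]
The last step uses the bound on the deficits. Since $H(\xi_\ell)\le\log(2BA_\ell)$, we get $I(\xi_\ell;C,V\mid i)\le H(T)+1$. As $X_\ell$ is a function of $(i,\xi_\ell)$, the chain rule proves the first claim.

Let $d$ and $d'$ be the digits of $U_i$ and $V_i$ at place value $A_\ell$, and let $\beta_\ell$ be the deficit of $d$. The higher digits of $U_i$ and $V_i$ agree, so $|\xi_\ell|<A_\ell$ implies $|d-d'|\le1$. Conditioning on the indicator of the event $|\xi_\ell|<A_\ell$, we obtain
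\[
\log B-\beta_\ell=H(d\mid P_\ell,d')\le H(d\mid d')\le1+\pi_\ell\log3+(1-\pi_\ell)\log B .
\]
Thus $\pi_\ell\le(3+\beta_\ell)/\log B$. The second claim follows because $\log B\ge15$ and $\sum_\ell\beta_\ell\le H(T)$.
\end{proof}

\subsection{Hiding and locating spikes of uncontrolled amplitude}

The law of $\xi_\ell$ depends on the coins. We construct noise that does not depend on the coins and works for every such law.

Let $Y_\ell$ be the vector $\Delta e_j$, with $(j,\Delta)$ uniform in $[q]\times\{-BA_\ell,\dots,BA_\ell\}$. Let $Z_0=0$. Obtain $Z'_\ell$ from $Z_{\ell-1}$ by adding $K$ independent copies of $Y_\ell$. Let $Z_\ell\triangleq Z'_\ell+Z''_\ell$, where $Z''_\ell$ is an independent copy of $Z'_\ell$. Then $Z_0,\dots,Z_L$ is a noise chain. We have $\|Z_\ell\|_1\le2\max\|Z_{\ell-1}\|_1+2KBA_\ell$, so induction on $\ell$ gives
\begin{equation}\label{eq:norms}
\|Z_{\ell-1}\|_1\le A_\ell/B^3\qquad\text{and}\qquad\|Z_\ell\|_1\le3KBA_\ell=\tfrac\eta2B^2A_\ell .
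\end{equation}
Put $\gamma_\ell\triangleq4(h(Z_\ell)-h(Z_{\ell-1}))/K$. These numbers telescope, and so
\begin{equation}\label{eq:gamma}
\sum_{\ell=1}^L\gamma_\ell\le4Sw/K\le4tw .
\end{equation}

\begin{lemma}\label{lem:hide}
Let $i$ be uniform in $[q]$. Let $\xi$ be an integer random variable, with any dependence on $i$, such that $|\xi|\le BA_\ell$. Then $J(\xi e_i;Z_\ell)\le\gamma_\ell$.
\end{lemma}
\begin{proof}
Write $N=BA_\ell$. Given $(i,\xi)$, choose $(\Delta_1,\Delta_2)$ uniformly among the pairs of integers in $[-N,N]$ whose sum is $\xi$. There are at least $N+1$ such pairs. So for $r=1,2$, each value of $(i,\Delta_r)$ has probability at most $1/(q(N+1))\le2/(q(2N+1))$. The law of $Y_\ell$ is therefore an equal mixture of the law of $\Delta_re_i$ and some other law. Lemma~\ref{lem:rules}(c), with $W$ indicating the component of the mixture, gives $J(\Delta_re_i;Z'_\ell)\le2J(Y_\ell;Z'_\ell)$. By Lemma~\ref{lem:rules}(e) and Lemma~\ref{lem:replicate},
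\[
J(\xi e_i;Z_\ell)\le J(\Delta_1e_i;Z'_\ell)+J(\Delta_2e_i;Z''_\ell)\le4J(Y_\ell;Z'_\ell)\le\frac{4(h(Z'_\ell)-h(Z_{\ell-1}))}K .
\]
Finally, $h(Z'_\ell)\le h(Z_\ell)$ by Lemma~\ref{lem:rules}(a).
\end{proof}

We now define the hard instance at scale $\ell$. Let
\[
Z^*_\ell\triangleq\sum_{j=-B^2}^{B^2}jZ_{\ell-1}^{(j)},
\]
where the $Z^{(j)}_{\ell-1}$ are independent copies of $Z_{\ell-1}$. The hard instance is
\begin{equation}\label{eq:hard}
B^2A_\ell\,e_i+Z^*_\ell+Z_\ell ,
\end{equation}
with $i$ uniform in $[q]$ and the three summands independent. By~\eqref{eq:norms}, $\|Z^*_\ell\|_1\le2BA_\ell\le\frac\eta2B^2A_\ell$. Hence $Z^*_\ell+Z_\ell$ is always $B^2A_\ell$-light, and $B^2A_\ell\le n$. Let $f_\ell$ be the probability, for the fixed coins, that the locator's decoder fails to find $i$ in~\eqref{eq:hard}.

\begin{lemma}\label{lem:locate}
For $X_\ell$ and $\pi_\ell$ as in Lemma~\ref{lem:collide},
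\[
J(X_\ell;Z_{\ell-1})\ge(1-f_\ell-\pi_\ell)\log q-\gamma_\ell-3\log B .
\]
\end{lemma}
\begin{proof}
If $|\xi_\ell|\ge A_\ell$, divide with remainder to write $B^2A_\ell=\mu\xi_\ell+\rho$, where $\mu$ and $\rho$ are integers with $|\mu|\le B^2$ and $0\le\rho<|\xi_\ell|<BA_\ell$. Otherwise set $\mu=\rho=0$. Let $X'\triangleq\mu X_\ell+\rho e_i$.

With probability $1-\pi_\ell$ we have $X'=B^2A_\ell e_i$. So the decoder finds $i$ from $\varphi(X'+Z^*_\ell+Z_\ell)$ with error probability at most $f_\ell+\pi_\ell$. This state depends on $i$ only through $X'$. Fano's inequality, Lemma~\ref{lem:rules}(e) and Lemma~\ref{lem:hide} give
\begin{align*}
(1-f_\ell-\pi_\ell)\log q-1\le J(X';Z^*_\ell+Z_\ell)&\le J(\mu X_\ell;Z^*_\ell)+J(\rho e_i;Z_\ell)\\
&\le J(\mu X_\ell;Z^*_\ell)+\gamma_\ell .
\end{align*}

For each possible value $j$ of $\mu$, the noise $Z^*_\ell$ has an independent summand distributed as $jZ_{\ell-1}$. Applying Lemma~\ref{lem:rules}(b) and (f) conditionally on $\mu=j$ shows that $J(\mu X_\ell;Z^*_\ell\mid\mu)\le J(X_\ell;Z_{\ell-1}\mid\mu)$. Using both halves of (c), we conclude that
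\[
J(\mu X_\ell;Z^*_\ell)\le H(\mu)+J(X_\ell;Z_{\ell-1}\mid\mu)\le\log(2B^2+1)+J(X_\ell;Z_{\ell-1}).
\]
The lemma follows since $1+\log(2B^2+1)\le3\log B$.
\end{proof}

\subsection{Summing over the scales}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
Lemma~\ref{lem:hide} gives $J(X_\ell;Z_\ell)\le\gamma_\ell$. Together with Lemma~\ref{lem:locate}, this yields
\[
J(X_\ell;Z_{\ell-1})-J(X_\ell;Z_\ell)\ge(1-f_\ell-\pi_\ell)\log q-2\gamma_\ell-3\log B .
\]
Substitute this into Lemma~\ref{lem:budget}, and use~\eqref{eq:frozen}, \eqref{eq:gamma} and Lemma~\ref{lem:collide}. For every outcome of the coins we obtain
\[
\sum_{\ell=1}^L\left(\frac45-f_\ell\right)\log q\le\frac{H(T)\log q}{\log B}+w\E|T|+8tw+L\bigl(2H(T)+1+3\log B\bigr).
\]

Now average over the coins. The instance~\eqref{eq:hard} does not depend on them, so each $f_\ell$ has mean at most $1/3$. The pair $(U,U')$ does not depend on them either, and $U'$ is obtained from $U$ by one update with $|\Delta|<M\le n$. So $|T|$ has mean at most $t$. By Fact~\ref{fact}(i), $H(T)$ has mean at most $t\log(4K)\le t\log B$. Dividing by $L$ gives
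\[
\frac7{15}\log q\le\frac{t\log n+9tw}L+6t\log B=O(t\log B),
\]
where we used $w=O(\log n)$ and $L\ge\log n/(10\log B)$. Hence $\lambda=O(t\log(2\lceil S/t\rceil))$, and Fact~\ref{fact}(ii) with $S'=S$ proves the theorem.
\end{proof}

\end{document}
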